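\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{indentfirst}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
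\DeclareMathOperator{\Lie}{Lie}

\title{Global N\'eron models and Bruhat-Tits models of quasi-reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $S$ be an excellent Dedekind scheme whose function field $K$ has positive characteristic. We prove that a smooth connected $K$-group without nontrivial unirational subgroups has a N\'eron model of finite type over $S$. For commutative groups, this is Conjecture II of Bosch, L\"utkebohmert and Raynaud.

Their Conjecture I, on N\'eron models that are locally of finite type, is known to fail when the residue fields are imperfect. We identify the missing hypothesis, a rigidity property of the rational curves in the group. It is always sufficient, and it is necessary when $S$ is a curve over a field.

Finally, we show that the same property, applied to a Cartan subgroup, decides whether a model of a quasi-reductive group is maximal up to finite index at almost all places. When the residue fields are perfect, every quasi-reductive group has a global parahoric model.
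\end{abstract}

\tableofcontents

\section*{Introduction}

This article studies how the local theories of a quasi-reductive group fit together when the place varies. A smooth connected affine group is \textit{quasi-reductive} if it has no nontrivial split unipotent normal subgroup. Over an imperfect field, this class contains the pseudo-reductive groups of \cite{CGP} as well as the wound unipotent groups. Solleveld \cite{Sol} attached buildings to such groups over local fields. Louren\c co \cite{Lou} treated excellent henselian discretely valued fields with perfect residue field and constructed parahoric group schemes. Chanfi \cite{Cha} then used the analytifications of these schemes to compactify the buildings.

All of this happens at a single place. Let now $S$ be an excellent Dedekind scheme with function field $K$ of characteristic $p>0$. A reductive $K$-group spreads out to a reductive group scheme, so that one model is hyperspecial at all but finitely many points of $S$. This fact underlies the adelic theory of reductive groups. The argument breaks down for quasi-reductive groups, because the closed fibres of a model need not be quasi-reductive. For instance, a wound unipotent group becomes split over every perfect residue field.

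The difficulty is already present for commutative groups, where the parahoric model is the identity component of the N\'eron model. In this case, Bosch, L\"utkebohmert and Raynaud made two conjectures in 1990 \cite[\S10.3]{BLR}. For a smooth connected commutative $K$-group $G$, they read as follows.
\begin{description}
\item[Conjecture I.] If $G$ does not contain $\GG_a$, then it has a N\'eron model over $S$ that is locally of finite type (a N\'eron lft-model).
\item[Conjecture II.] If $G$ has no nontrivial unirational subgroup, then it has a N\'eron model of finite type over $S$.
\end{description}
They proved Conjecture II for groups that have a regular compactification, so that it would follow from resolution of singularities, and they proved its converse when $S$ is a curve over a field. Overkamp and Suzuki \cite{OS}, using duality for relatively perfect unipotent groups, proved both conjectures when the residue fields of $S$ are perfect, and gave a counterexample to Conjecture I with imperfect residue fields. To our knowledge, Conjecture II has remained open in general, and no replacement for Conjecture I was known.

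Our first result proves Conjecture II. Here and below, algebraic groups are smooth and connected, but need not be commutative or affine.

\begin{thmx}\label{thmA}
Let $G$ be an algebraic $K$-group. If $G$ has no nontrivial unirational subgroup, then it has a N\'eron model of finite type over $S$. The converse holds if $S$ is a curve over a field.
\end{thmx}

The hypothesis that is missing from Conjecture I is the following.

\begin{defn*}
An algebraic $K$-group $G$ is \textit{rationally rigid} if, for each non-empty open subset $U \subset \PP^1_{\Ks}$ and each smooth connected $\Ks$-variety $Y$, every morphism $U \times Y \to G_{\Ks}$ has the form $(u,y) \mapsto f(u)h(y)$.
\end{defn*}

Tori are rationally rigid by Rosenlicht's lemma on the units of a product, and so are their Weil restrictions. The group $\GG_a$ is not, because of the map $(u,y) \mapsto uy$. Rigidity properties of this kind were studied for wound groups by Rosengarten \cite{Ros}.

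\begin{thmx}\label{thmB}
Let $G$ be an algebraic $K$-group.
\begin{enumerate}
\item If $G$ is rationally rigid, then it has a N\'eron lft-model over $S$.
\item If $S$ is a curve over a field and $G$ has a N\'eron lft-model over $S$, then $G$ is rationally rigid.
\item If the residue fields of $S$ are perfect and $G_{\Ks}$ does not contain $\GG_a$, then $G$ has a N\'eron lft-model over $S$.
\end{enumerate}
\end{thmx}

Thus, over a curve over an arbitrary field, the groups that have a N\'eron model of either kind are completely characterised. Some hypothesis on $S$ is needed for the converse statements, as the case of a local scheme shows. For commutative groups, assertion 3 is due to Overkamp and Suzuki. We give a short independent proof.

We then return to quasi-reductive groups. For a closed point $s \in S$, let $\mc O_s$ be the \textit{strict} henselisation of the local ring at $s$, and let $K_s$ be its fraction field.

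\begin{thmx}\label{thmC}
Let $G$ be a quasi-reductive $K$-group, $Z$ a Cartan subgroup, and $\mc G$ a model of $G$ over a dense open subset of $S$.
\begin{enumerate}
\item For almost all $s$, the group $\mc G(\mc O_s)$ lies in a unique maximal bounded subgroup $H_s$ of $G(K_s)$.
\item If $Z$ is rationally rigid, then $\mc G(\mc O_s)$ has finite index in $H_s$ for almost all $s$. The converse holds if $S$ is a curve over a field.
\item If the residue fields of $S$ are perfect, then $\mc G$ is parahoric at almost all $s$, with no condition on $Z$. In particular, $G$ has an affine model over $S$ that is parahoric at every closed point.
\end{enumerate}
\end{thmx}

The link between global parahoric models and the conjectures above was pointed out by Louren\c co \cite{Lou}. Our proof of Theorem \ref{thmC} does not use the classification of pseudo-reductive groups to compare $\mc G(\mc O_s)$ with $H_s$.

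Two difficulties have to be overcome. The first is to control infinitely many places at once without a regular compactification. We take an ultraproduct of the rings $\mc O_s$ and pass to its discrete quotient, as in the Ax-Kochen method. The result is a complete discrete valuation ring $O$ which contains $K$, and over which $G$ is therefore a constant group. Its residue field is usually inseparable over $K$. However, the excellence of $S$ forces $O$ itself to be geometrically regular over $K$. Popescu's theorem then takes the place of resolution of singularities and brings us back to smooth $K$-varieties.

The second difficulty is to understand the poles of a rational map from a smooth variety to $G$ along a divisor that is not generically smooth. We show that each such pole is also the pole of a rational curve in $G$. This is obtained by glueing a torsor on the projective line, a device familiar from work on the Grothendieck-Serre conjecture (see \cite{BCS} for a thorough study of such torsors under arbitrary groups). If there are no rational curves, then there are no poles. If rational curves cannot be deformed, then neither can poles.

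\subsection*{Structure of the article}

Section \ref{sect:curves} proves an extension theorem for rational maps to wound groups. Section \ref{sect:limit} transfers it to geometrically regular discrete valuation rings, and from there to almost all points of $S$. Section \ref{sect:neron} proves Theorems \ref{thmA} and \ref{thmB}, and Section \ref{sect:BT} proves Theorem \ref{thmC}. The Appendix applies Theorem \ref{thmB} to an explicit group.

\subsection*{Notations and preliminaries}

Throughout, $K$ has characteristic $p>0$ and $\Ks$ is a separable closure. Separable extensions need not be algebraic.

\subsubsection*{Algebraic groups}

Algebraic groups and their subgroups are smooth, connected and of finite type, unless otherwise stated. We call $G$ \textit{wound} if $G_{\Ks}$ contains neither $\GG_a$ nor $\GG_m$. For unipotent groups, this is the usual notion. By Chevalley's theorem, a unirational group is affine and every morphism from $\PP^1$ to an algebraic group is constant. We use the following results.
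\begin{enumerate}[(G1)]
\item An algebraic group is an extension of a \textit{pseudo-abelian variety}, that is a group with no nontrivial affine subgroup, by an affine group. A pseudo-abelian variety is commutative, is an extension of a unipotent group by an abelian variety, and stays pseudo-abelian over separable extensions \cite[\S2]{Tot}.
\item A wound unipotent group has a central series whose quotients are wound, commutative and $p$-torsion. It stays wound over separable extensions, and tori act trivially on it. Over an infinite field, a commutative $p$-torsion unipotent group is the kernel of a smooth surjective homomorphism $P: \GG_a^n \to \GG_a$. If the group is wound, one can arrange that the principal part of $P$ (the sum of the leading terms in each variable) has no nontrivial rational zero \cite[Appendix B]{CGP}.
\item Over a separably closed field, a commutative wound group has a compactification with no rational point at infinity \cite[10.2/7]{BLR}.
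\item (Weil) Over a normal noetherian base, a rational map from a smooth scheme to a smooth separated group scheme is a morphism as soon as it is defined in codimension $\le 1$ \cite[4.4/1]{BLR}.
\end{enumerate}

\subsubsection*{Models}

The scheme $S$ is connected, excellent and Dedekind of dimension 1, with function field $K$. It is a \textit{curve over a field} if it is of finite type over some field. \textit{Almost all} means all but finitely many closed points.

A \textit{model} of $G$ is a smooth separated group scheme of finite type with generic fibre $G$. Every $G$ has a model with connected fibres over a dense open subset of $S$, and any two models agree at almost all points. A \textit{N\'eron lft-model} is a smooth separated group scheme $\mc N$ such that $\mc N(Y) = G(Y_K)$ for every smooth $S$-scheme $Y$. It is a \textit{N\'eron model} if it is of finite type. Its identity component $\mc N^0$ is always of finite type. These notions are compatible with \'etale base change, localisation and strict henselisation.
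\begin{enumerate}[(N1)]
\item Over an excellent discrete valuation ring, a commutative wound group has a N\'eron model \cite[10.2/1]{BLR}. An extension, commutative or not, of two groups that have N\'eron models has one too \cite[7.5/1]{BLR}.
\item Split tori have N\'eron lft-models over $S$. If $G_{K'}$ has a N\'eron lft-model over the normalisation of $S$ in a finite extension $K'$, then $G$ has one over $S$ \cite[10.1/4 and 10.1/5]{BLR}.
\end{enumerate}

\subsubsection*{Commutative algebra}

A noetherian $K$-algebra $O$ is \textit{geometrically regular} if $O \otimes_K K'$ is regular for each finite purely inseparable extension $K'/K$. By Popescu's theorem \cite{Pop}, it is then a filtered colimit of smooth $K$-algebras. If $O$ is a domain, these may be taken to be domains.

\section{Rational curves in wound groups}\label{sect:curves}

In this section, $K$ is any field of characteristic $p$. Our goal is Proposition \ref{prop:extension}, which says how the rational curves in a wound group govern the poles of all rational maps to it.

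\subsection{D\'evissage}

\begin{lem}\label{lem:structure}
Let $G$ be an algebraic $K$-group such that $G_{\Ks}$ does not contain $\GG_a$.
\begin{enumerate}
\item The group $G$ has a unique maximal torus $T$. It is central and $G/T$ is wound.
\item If $G$ is wound, there is a normal series $G = G_0 \supset G_1 \supset \dots \supset G_r = 1$ such that $G_0/G_1$ is pseudo-abelian and the other quotients are commutative $p$-torsion wound unipotent groups. These quotients stay wound over every separable extension.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be the affine normal subgroup given by (G1). It contains every affine subgroup of $G$, also after a separable extension. Let $T$ be a maximal torus of $N$. For each cocharacter $\lambda$ of $T_{\Ks}$, the group $U_N(\lambda)$ is split unipotent \cite[2.1.10]{CGP}, hence trivial. So $T$ is central in $N$. It is then normal in $G$, hence central in $G$.

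Over $\Ks$, the preimage of a torus of $G/T$ is a torus, hence equals $T$. The preimage of a copy of $\GG_a$ would be a split solvable group containing $\GG_a$. Thus $G/T$ is wound. If $T=1$, then $N$ is wound unipotent, and assertion 2 follows from (G1) and (G2).
\end{proof}

\begin{lem}\label{lem:valuative}
Let $G$ be a wound $K$-group.
\begin{enumerate}
\item If $W$ is a valuation ring containing $K$ whose residue field is separable over $K$, then $G(\Frac W) = G(W)$.
\item If $O$ is an excellent discrete valuation ring whose fraction field $F$ is a separable extension of $K$, then $G_F$ has a N\'eron model over $O$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion 2 follows from Lemma \ref{lem:structure} and (N1).

For assertion 1, we may replace $W$ with its strict henselisation, a valuation ring that contains $\Ks$ and meets $\Frac W$ in $W$. Smooth surjections are then surjective on $W$-points, so Lemma \ref{lem:structure} reduces us to a commutative group. Let $\ol G$ be a compactification of $G_{\Ks}$ as in (G3). Its boundary has no point with values in a separable extension of $\Ks$, since the closure of such a point would be geometrically reduced and would have a $\Ks$-point. A point of $G(\Frac W)$ extends to a point of $\ol G(W)$, whose specialisation therefore lies in $G$.
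\end{proof}

\subsection{Rational rigidity}

Over a separably closed field, fix base points $u_0 \in U$ and $y_0 \in Y$. We call a morphism $f: U \times Y \to G$ \textit{pointed} if it is equal to $1$ on $\{u_0\} \times Y$ and on $U \times \{y_0\}$. For any $f$, the morphism
$$(u,y) \longmapsto f(u,y_0)^{-1}f(u,y)f(u_0,y)^{-1}f(u_0,y_0)$$
is pointed. Hence $G$ is rationally rigid if and only if all pointed morphisms are trivial.

The first assertion below is known (see \cite[\S10.3]{BLR} in the commutative case and \cite{Ros} in general). We include the short argument.

\begin{lem}\label{lem:separable}
Let $L$ be a separably closed field that is separable over $K$.
\begin{enumerate}
\item If $G$ has no nontrivial unirational subgroup, then each morphism from an open subset of $\PP^1_L$ to $G_L$ is constant. In particular, $G$ is wound.
\item If $G$ is rationally rigid, then so is $G_L$.
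\end{enumerate}
\end{lem}

\begin{proof}
The field $L$ is a filtered union of smooth $\Ks$-algebras. A non-constant rational curve over $L$, or a nontrivial pointed morphism, spreads out over one of them and specialises to an object of the same kind at a general $\Ks$-point. This proves assertion 2, and reduces assertion 1 to the case $L = \Ks$.

A subgroup generated by finitely many unirational varieties through $1$ is unirational. So $G_{\Ks}$ has a largest unirational subgroup $H$, which is affine and descends to $K$. As tori are unirational, $H$ has no nontrivial torus and is thus unipotent. If $H \neq 1$, let $H'$ be the last nontrivial term of its descending central series. It is commutative, defined over $K$, and unirational over a finite separable extension $K'$. The norm $R_{K'/K}(H'_{K'}) \to H'$ is surjective and its source is unirational over $K$, a contradiction.
\end{proof}

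\begin{lem}\label{lem:torus}
The group $G$ is rationally rigid if and only if $G_{\Ks}$ does not contain $\GG_a$ and the quotient $G/T$ of Lemma \ref{lem:structure} is rationally rigid.
\end{lem}

\begin{proof}
We may assume that $K = \Ks$ and that $G$ does not contain $\GG_a$. If $G/T$ is rationally rigid, then a pointed morphism to $G$ takes values in $T$, and is trivial by Rosenlicht's lemma.

Conversely, assume that $G$ is rationally rigid and let $f: U \times Y \to G/T$ be pointed. Shrink $U$ around $u_0$ so that it lies in an affine line. Then $\Pic(Y) \to \Pic(U \times Y)$ is onto, so that $f$ lifts to $G$ after shrinking $Y$ around $y_0$. The lift is a product of a function of $u$ and a function of $y$. Hence so is $f$, which is therefore trivial.
\end{proof}

\subsection{Realising poles on the projective line}

\begin{lem}\label{lem:P1}
Let $L$ be separably closed and $G$ be a wound $L$-group. Then every \'etale $G$-torsor over $\PP^1_L$ is trivial.
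\end{lem}

\begin{proof}
The conclusion is stable under extensions of groups. By Lemma \ref{lem:structure} and (G1), it is enough to treat commutative $p$-torsion unipotent groups, wound or not, and abelian varieties.

In the first case, write $G = \ker(P: \GG_a^n \to \GG_a)$ as in (G2). Since $H^1(\PP^1_L, \GG_a) = 0$, the group $H^1(\PP^1_L, G)$ is the cokernel of $P: L^n \to L$. It vanishes because $P$ is smooth and surjective.

If $G$ is an abelian variety, then $H^1(\PP^1_L, G)$ injects into $H^1(L(u), G)$ and is thus a torsion group. So each class comes from an fppf torsor under a finite group scheme $M = G[n]$. There is an exact sequence \cite[III.4.16]{Mil}
$$H^1(L, M) \to H^1(\PP^1_L, M) \to \Hom(M^D, \Pic_{\PP^1_L/L}),$$
where $M^D$ is the Cartier dual, and the last group is $\Hom(M^D, \ZZ) = 0$. Our class therefore comes from $H^1(L, G) = 0$.
\end{proof}

\begin{prop}\label{prop:poles}
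Let $L$ be separably closed and $G$ be a wound $L$-group. Let $x$ be a closed point of $\PP^1_L$, let $O$ be the henselisation of the local ring at $x$, and let $F = \Frac O$. Then
$$G(F) = G(\PP^1_L \setminus \{x\}) \cdot G(O).$$
\end{prop}

\begin{proof}
Let $g \in G(F)$. There is an \'etale morphism $C \to \PP^1_L$ such that the fibre over $x$ maps isomorphically to $x$, and such that $g$ comes from $G(C \setminus \{x\})$. Glue the trivial torsors over $\PP^1_L \setminus \{x\}$ and over $C$ by means of $g$. The resulting torsor has a global section by Lemma \ref{lem:P1}. Expressing this section in both trivialisations gives $g = fh$ with $f \in G(\PP^1_L \setminus \{x\})$ and $h \in G(C)$.
\end{proof}

\subsection{The extension theorem}

For commutative groups, the first assertion below is part of \cite[10.3/1]{BLR}.

\begin{prop}\label{prop:extension}
Let $G$ be a wound $K$-group, $B$ a smooth connected $K$-variety, and $B' \subset B$ a dense open subset.
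\begin{enumerate}
\item If $G$ has no nontrivial unirational subgroup, then each morphism $g: B' \to G$ extends to $B$.
\item Assume that $G$ is rationally rigid. Let $Y \to B$ be smooth of finite type, with geometrically connected fibres and a section $e$. Then each morphism $g: Y_{B'} \to G$ such that $g \circ e = 1$ extends to $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
By (G4), we only need to consider points of codimension 1. Let $\xi \in B \setminus B'$ be such a point, let $O_1$ be the strict henselisation of $\mc O_{B,\xi}$, and let $F_1 = \Frac O_1$.

\textit{Step 1: The ring $O_1$.} Choose \'etale coordinates $t_1, \dots, t_{n-1}, u$ near $\xi$. They map $\xi$ to the generic point of a hypersurface in $\AA^n_K$. After renumbering, the equation of this hypersurface involves $u$. So $O_1$ is the henselisation of $\AA^1_L$ at a closed point $x$, where $L$ is a separable closure of $K(t_1, \dots, t_{n-1})$. Note that $L$ is separable over $K$.

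\textit{Step 2: Assertion 1.} Proposition \ref{prop:poles} gives $g = fh$ with $f \in G(\PP^1_L \setminus \{x\})$ and $h \in G(O_1)$. By Lemma \ref{lem:separable}, the map $f$ is constant. Hence $g \in G(O_1)$, that is $g$ is defined at $\xi$.

\textit{Step 3: Assertion 2.} Let $\eta$ be the generic point of the fibre $Y_\xi$, and let $O_2 \supset O_1$ be the strict henselisation of $\mc O_{Y,\eta}$. Choose relative \'etale coordinates $y_1, \dots, y_d$ near $\eta$, and let $L'$ be a separable closure of $L(y_1, \dots, y_d)$. Then $O_2$ is the henselisation of $\AA^1_{L'}$ at the unique point $x'$ above $x$. Proposition \ref{prop:poles} gives
$$g = fh, \qquad f \in G(\PP^1_{L'} \setminus \{x'\}), \quad h \in G(O_2).$$
The field $L'$ is a filtered union of coordinate rings of smooth connected $L$-varieties, and $G_L$ is rationally rigid by Lemma \ref{lem:separable}. Therefore $f = f_0 c$, with
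$$f_0 \in G(\PP^1_L \setminus \{x\}) \subset G(F_1) \quad \text{and} \quad c \in G(L') \subset G(O_2).$$
The rational map $f_0^{-1}g$ from $Y_{O_1}$ to $G_{O_1}$ is thus defined on the generic fibre and at the generic point of the special fibre, which is irreducible. By (G4), it is a morphism. Restricting it to the section $e$, we find that $f_0^{-1} \in G(O_1)$. Hence $g = f_0ch$ lies in $G(O_2)$, and $g$ is defined at $\eta$.
\end{proof}

\section{Passing to almost all places}\label{sect:limit}

We first carry Proposition \ref{prop:extension} over to geometrically regular discrete valuation rings. We then show that such rings arise as limits of the rings $\mc O_s$.

\subsection{Constant groups over geometrically regular rings}

The following lemma will be used here and in Section \ref{sect:BT}.

\begin{lem}\label{lem:forms}
Let $\Phi(x) = \sum_{j=1}^n x_j^{q_j} v_j$, where the $v_j$ lie in a finite-dimensional $K$-vector space $E$ and the $q_j$ are powers of $p$. Assume that $\Phi$ is injective on $K^n$. Let $A$ be a $K$-algebra such that $A \otimes_K K'$ is a normal domain for each finite purely inseparable extension $K'/K$. If $x \in (\Frac A)^n$ satisfies $\Phi(x) \in A \otimes_K E$, then $x \in A^n$.
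\end{lem}

\begin{proof}
We argue by induction on $\sum q_j$. Assume first that some $q_j$ is equal to $1$. The vectors $v_j$ with $q_j = 1$ are linearly independent. Modulo their span, $\Phi$ induces an injective map of the same kind in the other variables. By induction, these variables take values in $A$. Then $\sum_{q_j = 1} x_jv_j$ lies in $A \otimes_K E$, so the remaining $x_j$ lie in $A$ as well.

Assume now that $q_j \ge p$ for all $j$, and identify $E$ with $K^m$. Let $K'$ be generated by the $p$-th roots of the coordinates of the $v_j$, and set $\Psi(x) = \sum x_j^{q_j/p} v_j^{1/p}$. This is an injective map of the same kind, with values in the $K$-vector space $K'^m$. The coordinates of $\Psi(x)$ have their $p$-th powers in $A$, so they lie in the normal domain $A \otimes_K K'$. We conclude by induction.
\end{proof}

\begin{prop}\label{prop:constant}
Let $O$ be a complete discrete valuation ring that is a geometrically regular $K$-algebra, with fraction field $F$ and separably closed residue field $\kappa$. Let $G$ be a wound $K$-group.
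\begin{enumerate}
\item If $G$ has no nontrivial unirational subgroup, then $G(F) = G(O)$.
\item If $G$ is rationally rigid, then $G(O)$ has finite index in $G(F)$.
\item If $\kappa$ is algebraically closed, then $G(O)$ has finite index in $G(F)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi$ be a uniformiser. By Popescu's theorem, $O$ is a filtered colimit of smooth $K$-domains $A$, and we may assume that $\pi$ comes from each of them.

\textit{(Assertion 1)} A point of $G(F)$ comes from some $G(A[1/\pi])$. By Proposition \ref{prop:extension}, it comes from $G(A)$.

\textit{(Assertion 2)} The extension $F/K$ is separable, so $G_F$ has a N\'eron model $\mc N$ over $O$ by Lemma \ref{lem:valuative}. The scheme $\mc N^0$ and its unit section descend to a smooth scheme $Y$ of finite type over some $A$, with geometrically connected fibres and a section $e$ \cite[\S8, 9.7.7, 17.7.8]{EGA}. After enlarging $A$, the projection $\mc N^0_F = G_F \to G$ descends to a morphism $g: Y_{A[1/\pi]} \to G$ with $g \circ e = 1$. By Proposition \ref{prop:extension}, it extends to $Y$. Hence $\mc N^0(O) \subset G(O)$. As $\mc N$ is of finite type, $\mc N^0(O)$ has finite index in $\mc N(O) = G(F)$.

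\textit{(Assertion 3)} Smooth surjections are surjective on $O$-points, so finiteness of the index is stable under extensions of groups. Pseudo-abelian varieties are covered by assertion 1. By Lemma \ref{lem:structure} and (G2), we may thus assume that $G = \ker(P: \GG_a^n \to \GG_a)$, where the principal part $\Phi(x) = \sum c_jx_j^{q_j}$ of $P$ is injective on $K^n$.

Write $O = \kappa[[\pi]]$. Since $G_F$ has a N\'eron model, the points of $G(F) \subset F^n$ have poles of order bounded by some $N$. Taking polar parts embeds $G(F)/G(O)$ in
$$D = \{x \in (\kappa\pi^{-1} \oplus \dots \oplus \kappa\pi^{-N})^n \mid P(x) \in O\},$$
which is a Zariski-closed subgroup of $\kappa^{nN}$. Suppose that $D$ is infinite. As $\kappa$ is algebraically closed, $D$ contains a copy of $\GG_a$. This is a nonzero $n$-tuple of additive polynomials $x_j(a)$, with coefficients in $\pi^{-1}\kappa[\pi^{-1}]$, such that $P(x(a)) \in O$ for all $a \in \kappa$. All the coefficients of the polynomial $P(x(a))$ then lie in $O$.

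Let $d = \max_j q_j \deg x_j$. Let $\zeta_j$ be the leading coefficient of $x_j$ if $q_j \deg x_j = d$, and $0$ otherwise. The coefficient of $a^d$ in $P(x(a))$ is $\Phi(\zeta)$. So $\Phi(\zeta) \in O$ while $\zeta \notin O^n$, which contradicts Lemma \ref{lem:forms}.
\end{proof}

\subsection{Limits of closed points}\label{sect:ultra}

Let $\Sigma$ be an infinite set of closed points of $S$. Discarding finitely many of them, we may assume that $S = \Spec R$ is affine. Choose a non-principal ultrafilter $\mc U$ on $\Sigma$ and form the ultraproduct
$$V = \prod\nolimits_{\mc U} \mc O_s.$$
It is a valuation ring whose maximal ideal is generated by the class $\pi$ of a family of uniformisers. A nonzero element of $R$ is a unit in almost all $\mc O_s$, so $V$ contains $K$. The ideal $\mf p = \bigcap_n \pi^nV$ is prime and $V/\mf p$ is a discrete valuation ring. We denote its completion by $O$ and set $F = \Frac O$.

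\begin{prop}\label{prop:limit}
We keep the above notation.
\begin{enumerate}
\item For each finite purely inseparable extension $K'/K$, the ring $V \otimes_K K'$ is a valuation ring.
\item The $K$-algebra $O$ is geometrically regular. Its residue field is separably closed, and is algebraically closed if the residue fields of $S$ are perfect.
\item If $G$ is wound and $\mc G$ is a model of $G$ over a dense open subset of $S$, there is an injection
$$\prod\nolimits_{\mc U} \big(G(K_s)/\mc G(\mc O_s)\big) \hookrightarrow G(F)/G(O).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $R'$ be the normalisation of $R$ in $K'$. Because $R$ is excellent, $R'$ is a finite projective $R$-module. Each ring $\mc O_s \otimes_R R'$ is local and ind-\'etale over $R'$. It is therefore a discrete valuation ring, whose ramification index over $\mc O_s$ is at most $[K':K]$. The ultraproduct of these rings is $V' = V \otimes_R R' = V \otimes_K K'$, which proves assertion 1.

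The maximal ideal of $V'$ is generated by an element $\pi'$, and $\pi V' = \pi'^eV'$ for some integer $e$. As $V'$ is free of finite rank over $V$, we get
$$\mf pV' = \bigcap_n \pi^nV' = \bigcap_n \pi'^nV'.$$
So $(V/\mf p) \otimes_K K'$ is a discrete valuation ring, and so is its completion $O \otimes_K K'$. The residue field of $O$ is the ultraproduct of those of the $\mc O_s$. This proves assertion 2.

Since $\mc G$ is of finite presentation and the $\mc O_s$ are local, the left-hand side of assertion 3 is $G(\Frac V)/G(V)$. The residue field of the valuation ring $V_{\mf p}$ is a subfield of $F$, hence is separable over $K$. Lemma \ref{lem:valuative} gives $G(\Frac V) = G(V_{\mf p})$, and reduction defines a homomorphism $G(\Frac V) \to G(F)$. Finally, $V$ is the preimage of $O$ under $V_{\mf p} \to F$. Working in an affine open subset of $G$ that contains the image of the closed point of $\Spec O$, we see that the preimage of $G(O)$ is $G(V)$.
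\end{proof}

\begin{thm}\label{thm:index}
Let $G$ be a wound $K$-group and $\mc G$ a model of $G$ over a dense open subset of $S$.
\begin{enumerate}
\item If $G$ has no nontrivial unirational subgroup, then $G(K_s) = \mc G(\mc O_s)$ for almost all $s$.
\item If $G$ is rationally rigid, or if the residue fields of $S$ are perfect, then $\mc G(\mc O_s)$ has finite index in $G(K_s)$ for almost all $s$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that the set $\Sigma$ of points at which the conclusion fails is infinite. By Proposition \ref{prop:limit}, the set $G(F)/G(O)$ has at least two elements in the first case, and is infinite in the second. This contradicts Proposition \ref{prop:constant}.
\end{proof}

\section{N\'eron models}\label{sect:neron}

We now prove Theorems \ref{thmA} and \ref{thmB}, beginning with the existence statements.

\subsection{Existence}

\begin{lem}\label{lem:finite_index}
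Let $O$ be a strictly henselian discrete valuation ring. Let $\varphi: \mc G \to \mc G'$ be a homomorphism of models over $O$ with connected fibres, equal to the identity on the generic fibre. If $\mc G(O)$ has finite index in $\mc G'(O)$, then $\varphi$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\kappa$ be the residue field. The map $\mc G'(O) \to \mc G'(\kappa)$ is onto and $\mc G'(\kappa)$ is dense in $\mc G'_\kappa$. So finitely many translates of the image of $\varphi_\kappa$ cover the connected group $\mc G'_\kappa$, and $\varphi_\kappa$ is surjective. Its kernel is finite because both groups have the same dimension. Thus $\varphi$ is surjective, quasi-finite and birational, with normal target. It is an isomorphism by Zariski's main theorem.
\end{proof}

The glueing argument in the next proof is that of \cite[10.1/9]{BLR}.

\begin{prop}\label{prop:glueing}
Let $G$ be a wound $K$-group and $\mc G$ a model of $G$ over a dense open subset of $S$. If $\mc G(\mc O_s)$ has finite index in $G(K_s)$ for almost all $s$, then $G$ has a N\'eron lft-model over $S$. If the index is $1$ for almost all $s$, then this model is of finite type.
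\end{prop}

\begin{proof}
By Lemma \ref{lem:valuative}, the group $G$ has a N\'eron model $\mc N_s$ over the local ring of each closed point $s$. By Lemma \ref{lem:finite_index}, there is a dense open subset $S_0$ over which $\mc G$ has connected fibres, and such that the canonical map from $\mc G$ to $\mc N_s^0$ is an isomorphism at each $s \in S_0$. We restrict $\mc G$ to $S_0$.

Spread out each $\mc N_s$ over a neighbourhood of $s$, small enough for it to coincide with $\mc G$ away from $s$. Glue all these schemes to $\mc G$ along the evident open subschemes. We obtain a smooth $S$-scheme $\mc N$ whose localisation at each $s$ is $\mc N_s$. In particular, it is separated. If $Y$ is smooth of finite type over $S$, a morphism $Y_K \to G$ extends to a morphism to $\mc G$ over a dense open subset of $S$, and extends at each of the remaining points by the local N\'eron property. So $\mc N$ is a N\'eron lft-model.

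If the index at $s \in S_0$ is $1$, then $\mc N_s = \mc N_s^0$. Under the second hypothesis, only finitely many pieces are therefore needed.
\end{proof}

\begin{proof}[Proof of the existence statements in Theorems \ref{thmA} and \ref{thmB}]
If $G$ has no nontrivial unirational subgroup, then it is wound by Lemma \ref{lem:separable}. It has a N\'eron model of finite type by Theorem \ref{thm:index} and Proposition \ref{prop:glueing}.

Assume now the hypothesis of assertion 1 or 3 of Theorem \ref{thmB}. In both cases, $G_{\Ks}$ does not contain $\GG_a$. Let $T$ be the maximal torus of $G$. By (N2), we may replace $K$ with a finite separable extension and assume that $T$ is split. Let $\mc T$ be its N\'eron lft-model. The wound group $Q = G/T$ has a N\'eron lft-model $\mc Q$, by Lemma \ref{lem:torus}, Theorem \ref{thm:index} and Proposition \ref{prop:glueing}.

The scheme $\mc Q$ is regular, so line bundles on the generic fibre of a quasi-compact open subset of $\mc Q$ extend to that subset. Hence $\mc Q$ is covered by open subsets $W_j$ such that the $T$-torsor $G \to Q$ is trivial over $(W_j)_K$. By the N\'eron property, the transition functions extend to morphisms $W_j \cap W_l \to \mc T$. They define a $\mc T$-torsor $\mc N \to \mc Q$ with generic fibre $G$. The scheme $\mc N$ is smooth and separated, and it inherits the N\'eron property from $\mc Q$ and $\mc T$.
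\end{proof}

\subsection{Necessity over curves}

The converse statements rely on the fact that a curve has many points at which a given function acquires a root.

\begin{lem}\label{lem:roots}
Assume that $S$ is a curve over a field $k$. Let $b \in K$ and let $q$ be a power of $p$. There are infinitely many $s$ such that $b$ is regular at $s$ and becomes a $q$-th power in the residue field of $\mc O_s$.
\end{lem}

\begin{proof}
If $b$ is transcendental over $k$, then it takes almost all values in $\ol{\FF}_p$, and these are $q$-th powers in $\ol{\FF}_p$. Otherwise, we may replace $k$ with $k(b)$ and assume that $b \in k$. Choose $t \in K$ transcendental over $k$. For almost all $a \in \ol{\FF}_p$, the closed point of $\AA^1_k$ defined by $a + b^{1/q}$ is the image under $t$ of some $s \in S$. The residue field of $\mc O_s$ then contains $b^{1/q}$.
\end{proof}

\begin{proof}[Proof of the converse statements in Theorems \ref{thmA} and \ref{thmB}]
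Let $\mc N$ be a N\'eron lft-model of $G$ over the curve $S$. We treat two situations at once.
\begin{enumerate}[(i)]
\item The model $\mc N$ is of finite type, $Y$ is a point, and $f: U \times Y \to G_{\Ks}$ is arbitrary. We set $\mc G = \mc N$.
\item The morphism $f: U \times Y \to G_{\Ks}$ is pointed. We set $\mc G = \mc N^0$.
\end{enumerate}
We claim that $f$ extends to $\PP^1 \times Y$. It is then independent of $u$, which proves both statements.

We may replace $S$ with any connected scheme that is \'etale and of finite type over it. So we may assume that $U$, $Y$, $y_0$ and $f$ are defined over $K$, that $\infty \in U$, and that each point of $\PP^1_K \setminus U$ has an equation $u^q = b$, with $q$ a power of $p$ and $b$ regular on $S$. We may also assume that $(Y, y_0)$ extends to a smooth pointed $S$-scheme $\mc Y$ with geometrically connected fibres, and that $\mc G$ is open in a proper $S$-scheme $\ol{\mc G}$.

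Let $D \subset \AA^1_S$ be one of the divisors $u^q = b$, and let $\zeta$ be the generic point of $D \times_S \mc Y$. By (G4), it suffices to show that $f$ is defined at $\zeta$ as a map to $G$. Suppose that it is not. By properness, $f$ defines a morphism to $\ol{\mc G}$ on an open subset $W$ of $\PP^1_S \times_S \mc Y$ containing $\zeta$. It maps $\zeta$, and hence all of $W \cap (D \times_S \mc Y)$, into $\ol{\mc G} \setminus \mc G$. For almost all closed points of $D$, the set $W$ contains the generic point of the corresponding fibre of $D \times_S \mc Y$.

By Lemma \ref{lem:roots}, one of these closed points is the specialisation of an element $c \in \AA^1(\mc O_s)$, for some $s$. Modifying $c$ by an element of the maximal ideal, we may assume that $c \in U(K_s)$. The morphism $f(c, \cdot): \mc Y_{K_s} \to G_{K_s}$ then specialises into $\ol{\mc G} \setminus \mc G$ at the generic point of the special fibre of $\mc Y_{\mc O_s}$.

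On the other hand, the N\'eron property extends $f(c, \cdot)$ to a morphism $\mc Y_{\mc O_s} \to \mc N$. In case (ii), this morphism takes values in $\mc N^0$, because the fibres are connected and $f(c, y_0) = 1$. So it takes values in $\mc G$ in both cases, a contradiction.
\end{proof}

\section{Models of quasi-reductive groups}\label{sect:BT}

In this section, we prove Theorem \ref{thmC}. We define $H_s$ by means of the geometric reductive quotient of $G$, and show that the gap between $\mc G(\mc O_s)$ and $H_s$ comes entirely from a Cartan subgroup.

Let $G$ be quasi-reductive, $T$ a maximal torus and $Z = Z_G(T)$. A finite separable extension of $K$ does not change $\mc O_s$ for almost all $s$. We may thus assume that $T$ is split and that the Weyl group has a set $\dot W$ of representatives in $N_G(T)(K)$. The nilpotent group $Z$ is quasi-reductive \cite[C.2.12]{CGP}, so it does not contain $\GG_a$ over $\Ks$, and $Q = Z/T$ is wound.

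Let $K'/K$ be a finite purely inseparable extension over which the geometric unipotent radical of $G$ is defined, and let $i: G_{K'} \to G'$ be the quotient by this radical. The group $G'$ is split reductive, and $i$ identifies $T_{K'}$ with a maximal torus $T'$. Let $\mc G'$ be a Chevalley model of $(G', T')$. Set $K'_s = K_s \otimes_K K'$, let $\mc O'_s$ be the valuation ring of this field, and define
$$H_s = \{g \in G(K_s) \mid i(g) \in \mc G'(\mc O'_s)\}, \qquad Z_s = Z(K_s) \cap H_s.$$
Choose a cocharacter $\lambda$ of $T$ with centraliser $Z$, and set $U^\pm = U_G(\pm\lambda)$. Calligraphic letters denote models of the corresponding groups. We discard finitely many points of $S$ whenever this is needed to spread out one of the finitely many morphisms below. In particular, we have $\dot W \subset \mc G(\mc O_s) \subset H_s$.

\subsection{The root groups}

\begin{lem}\label{lem:root_groups}
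For almost all $s$, we have $U^\pm(K_s) \cap H_s = \mc U^\pm(\mc O_s)$.
\end{lem}

\begin{proof}
We first check that $i$ is injective on $U^\pm(\Ks)$. Let $M$ be the Zariski closure of $\{g \in G(\Ks) \mid i(g) = 1\}$. It is a smooth normal unipotent subgroup of $G_{\Ks}$, possibly disconnected. Its identity component $M^0$ is wound because $G$ is quasi-reductive, so $T$ centralises $M^0$ by (G2). For $m \in M(\Ks)$, the map $t \mapsto tmt^{-1}m^{-1}$ is then a homomorphism from $T$ to $M^0$, hence is trivial. So $M \subset Z$, and $M$ meets $U^\pm$ trivially.

As a variety, $U^\pm$ is the product of the groups $U_a$ attached to the half-lines $a \subset X^*(T)_{\RR}$ that contain a weight of $\Lie U^\pm$ \cite[3.3.6 and 3.3.11]{CGP}. The map $i$ carries this to the analogous decomposition in $G'$. By the above, $U_a(\Ks)$ injects into the points of a root group $U'_a \simeq \GG_a$ of $G'$. So $U_a$ is commutative and $p$-torsion. By \cite[B.4.3]{CGP}, it is a vector group with linear coordinates $x_j$ that are eigenvectors for $T$.

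The homomorphism $i: (U_a)_{K'} \to U'_a$ is $T$-equivariant, so each $x_j$ occurs in it in a single degree. It thus has the form $\Phi(x) = \sum_j c_jx_j^{q_j}$ with $c_j \in K'$, and it is injective on $K$-points. Suppose that, for infinitely many $s$, there is a non-integral point $x_s \in U_a(K_s)$ with $\Phi(x_s) \in \mc O'_s$. In the ultraproduct $V$ of Section \ref{sect:ultra}, we get a non-integral point $x \in U_a(\Frac V)$ with $\Phi(x) \in V \otimes_K K'$. This contradicts Lemma \ref{lem:forms}, which applies to $V$ by Proposition \ref{prop:limit}.
\end{proof}

\subsection{The maximal bounded subgroup}

\begin{prop}\label{prop:Hs}
The following hold for almost all $s$.
\begin{enumerate}
\item We have $H_s = \dot W \cdot \mc U^-(\mc O_s) \cdot Z_s \cdot \mc U^+(\mc O_s) = \mc G(\mc O_s) \cdot Z_s$.
\item The group $H_s$ is bounded, and contains every bounded subgroup that contains $\mc G(\mc O_s)$.
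\item The index of $\mc G(\mc O_s)$ in $H_s$ is finite if and only if the index of $\mc Q(\mc O_s)$ in $Q(K_s)$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{(Assertion 1)} Let $\Omega = U^-ZU^+$ be the open cell of $G$ and $\Omega'$ that of $\mc G'$. The unipotent group $\ker i$ is the product of its intersections with the three factors \cite[2.1.12]{CGP}. It follows that $\Omega_{K'}$ is the preimage under $i$ of the generic fibre of $\Omega'$.

The translates $i(n)\Omega'$, for $n \in \dot W$, cover $\mc G'$. So each $g \in H_s$ can be written $nu^-zu^+$, where $u^\pm \in U^\pm(K_s)$ and $z \in Z(K_s)$ have integral images under $i$. Lemma \ref{lem:root_groups} gives the first equality. It also shows that $Z_s$ normalises $\mc U^+(\mc O_s)$, whence the second.

\textit{(Assertion 2)} The homomorphism $Z \to Q \times R_{K'/K}(T')$ has trivial scheme-theoretic kernel, so it is a closed immersion. It maps $Z_s$ into $Q(K_s) \times T'(\mc O'_s)$, which is bounded because $Q$ has a N\'eron model over $\mc O_s$. Hence $Z_s$ is bounded, and so is $H_s$.

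Let $\Gamma \supset \mc G(\mc O_s)$ be a bounded subgroup. Then $i(\Gamma)$ fixes a point $y$ in the Bruhat-Tits building of the split group $G'$ over $K'_s$ \cite{BT}. As the residue field is infinite, there is $t \in \mc T(\mc O_s)$ such that $\alpha(t) - 1$ is a unit for each root $\alpha$ of $G'$. Such an element only fixes points of the apartment of $T'$. Indeed, write $y = vy_0$, with $y_0$ in this apartment and $v \in U_{G'}(\lambda)(K'_s)$. Then $v^{-1}tvt^{-1}$ fixes $y_0$, and an induction on the height of the roots shows that $v$ fixes $y_0$ (compare \cite[3.6.1]{Tits}).

Since $y$ is also fixed by $i(\dot W)$, it is the hyperspecial point attached to $\mc G'$. A bounded subgroup that fixes this point lies in $\mc G'(\mc O'_s)$. Therefore $\Gamma \subset H_s$.

\textit{(Assertion 3)} As $\mc Z$ is closed in $\mc G$, assertion 1 identifies $H_s/\mc G(\mc O_s)$ with $Z_s/\mc Z(\mc O_s)$. The maps $Z(K_s) \to Q(K_s)$ and $\mc Z(\mc O_s) \to \mc Q(\mc O_s)$ are onto, and $Z_s \cap T(K_s) = \mc T(\mc O_s)$. So $Z_s/\mc Z(\mc O_s)$ is in bijection with $\ol Z_s/\mc Q(\mc O_s)$, where $\ol Z_s$ is the image of $Z_s$ in $Q(K_s)$. Finally, $Q(K_s)/\ol Z_s$ embeds in the finite group $T'(K'_s)/T'(\mc O'_s)T(K_s)$.
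\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Assertion 1 is contained in Proposition \ref{prop:Hs}. By Lemma \ref{lem:torus}, the group $Z$ is rationally rigid if and only if $Q$ is. In that case, the index of $\mc G(\mc O_s)$ in $H_s$ is finite for almost all $s$, by Theorem \ref{thm:index} and Proposition \ref{prop:Hs}. Conversely, if this index is finite for almost all $s$, then $Q$ has a N\'eron lft-model by Proposition \ref{prop:glueing}. When $S$ is a curve, $Q$ is then rationally rigid by Theorem \ref{thmB}. This proves assertion 2.

Assume that the residue fields are perfect. By Theorem \ref{thm:index} again, the index is finite for almost all $s$. Fix such an $s$, at which $\mc G$ is affine with connected fibres and Proposition \ref{prop:Hs} holds. Let $K_s^h$ be the fraction field of the henselisation of the \textit{original} scheme $S$ at $s$. We use two results of Louren\c co \cite[Th\'eor\`emes 1.2 and 4.9]{Lou}. First, the building $\mc B(G, K_s^h)$ is the set of Galois-fixed points of $\mc B(G, K_s)$. Second, for each of its points $x$, the parahoric group scheme $\mc G_x$ is the largest affine model with connected fibres whose $\mc O_s$-points fix $x$.

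Each group $\mc U_a(\mc O_s)$ fixes a point of the apartment of $T$, and so does $Z_s$. By assertion 1 of Proposition \ref{prop:Hs}, the orbits of $\mc G(\mc O_s)$ in $\mc B(G, K_s)$ are therefore bounded. Its fixed points thus form a non-empty closed convex subset, which is Galois-stable. Projecting a Galois-fixed point onto this subset, we get a point $x \in \mc B(G, K_s^h)$ fixed by $\mc G(\mc O_s)$, and hence a homomorphism $\mc G \to \mc G_x$. The group $\mc G_x(\mc O_s)$ is bounded, so it lies in $H_s$ and contains $\mc G(\mc O_s)$ with finite index. By Lemma \ref{lem:finite_index}, we have $\mc G = \mc G_x$.

At each of the finitely many remaining points, choose any parahoric model. It descends from the henselisation to the local ring \cite[6.2, D.4]{BLR}, and can be glued to $\mc G$. This completes the proof.
\end{proof}

\section{Appendix: A wound group that is not rationally rigid}

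We show how the failure of Conjecture I, discovered in \cite{OS}, can be read off from Theorem \ref{thmB}. The group below is a standard example, closely related to logarithmic $2$-forms. Groups of this kind play an important part in \cite{Ros}.

Let $a, b \in K$ be $p$-independent, with $p$-th roots $\alpha$ and $\beta$, and let $K' = K(\alpha, \beta)$. Write the points of $R_{K'/K}(\GG_a)$ as $x = \sum_{0 \le j,l < p} x_{jl}\alpha^j\beta^l$. Let $C$ be the subgroup defined by
$$x_{p-1,p-1} = \sum_{j,l} a^jb^lx_{jl}^p,$$
whose right-hand side is $x^p$. Over an algebraic closure, $C$ is a vector group, so it is smooth and connected. It is wound because the right-hand side has no nontrivial zero over $\Ks$.

Set $U = \PP^1 \setminus \{u^p = a\}$ and $Y = \PP^1 \setminus \{y^p = b\}$, and consider
$$f(u,y) = \frac{1}{(\alpha - u)(\beta - y)} = \frac{(\alpha - u)^{p-1}(\beta - y)^{p-1}}{(a - u^p)(b - y^p)}.$$
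The coefficient of $\alpha^{p-1}\beta^{p-1}$ in $f$ is $(a-u^p)^{-1}(b-y^p)^{-1} = f^p$. So $f$ is a nonzero morphism $U \times Y \to C$, and it vanishes when $u = \infty$ or $y = \infty$. Thus $C$ is not rationally rigid.

\begin{cor}
Let $S$ be a curve over a field $k$ of characteristic $p$. Conjecture II holds for $S$. Conjecture I holds for $S$ if and only if $k$ is perfect.
\end{cor}

\begin{proof}
The first statement is Theorem \ref{thmA}. If $k$ is perfect, we apply assertion 3 of Theorem \ref{thmB}, noting that a commutative group that does not contain $\GG_a$ over $K$ does not contain it over $\Ks$. If $k$ is imperfect, then $[K:K^p] \ge p^2$, so the group $C$ exists. It has no N\'eron lft-model by assertion 2 of Theorem \ref{thmB}.
\end{proof}

\end{document}
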